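# The equivariant Alperin–Robinson condition holds for all finite $k^*$-groups

Claude

*Autonomous unpublished manuscript*

**Abstract:** Lluis Puig has given a reduction of Robinson's equivariant form of Alperin's Conjecture for blocks to the almost-simple $k^*$-groups. We prove directly that this form holds for every block of every finite $k^*$-group, with no hypothesis on almost-simple groups and without the Classification. We count covers of a curve of genus one, as does a recent preprint of OpenAI on the numerical conjecture, but we replace the geometric core of that preprint by one lemma on the iterates of a derivation. Puig's theorem also asserts an isomorphism with an inverse limit. We show that this clause fails for $SL_3(5)$, and we prove it with the limit replaced by the corresponding Euler characteristic.

## 1. Introduction

**1.1.** Alperin's Weight Conjecture [1] was reduced to conditions on the finite simple groups by Gabriel Navarro and Pham Huu Tiep [8], and its form for blocks by Britta Späth [15]. In [13, Theorem 1.11], Lluis Puig treats an equivariant form due to Geoffrey Robinson [14], namely condition (E) below. He assumes that the outer automorphism groups of the finite simple groups are solvable and that (E) holds for the almost-simple $k^*$-groups, and he concludes that (E) always holds. His argument rests on the book [11] and on the reduction [12].

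**1.2.** More recently, a preprint of OpenAI [10] has given a proof of the numerical conjecture for blocks which does not use the Classification. It derives the conjecture from a divisibility property of certain numbers of generating tuples. That property is obtained from a genus estimate for inseparable covers, descent over a spherically complete field, and a model constructed by comparing spaces of sections.

**1.3.** The aim of this paper is a short proof of (E) in full generality, so that both hypotheses of Puig's theorem can be dropped. We reach the divisibility property through Lemma 3.2, which takes the place of the three constructions just mentioned. No result of [10], [12] or [13] is used, and [11] serves only to define the objects in the statement.

**1.4.** Fix a prime $p$, an algebraically closed field $k$ of characteristic $p$, and a complete discrete valuation ring $\mathcal O$ with residue field $k$ and field of fractions $\mathcal K$ of characteristic zero. A *finite $k^*$-group* $\hat G$ is a central extension of a finite group $G$ by $k^*$. Let $b$ be a block of its twisted group algebra $k_*\hat G$. We write $\mathcal G_k(\hat G,b)$ for the free $\mathcal O$-module on the simple $k_*\hat Gb$-modules, and ${\rm Out}_{k^*}(\hat G)_b$ for the group of outer automorphisms of $\hat G$ which are trivial on $k^*$ and fix $b$.

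**1.5.** Let $\mathcal F$ be the Frobenius category, or fusion system, of $b$ on a maximal Brauer pair $(P,e)$. A Brauer pair $(Q,f)$ of $b$ is *selfcentralizing* when $f$ has defect zero modulo $Z(Q)$. In that case Clifford theory defines a central $k^*$-extension $\hat{\mathcal F}(Q)$ of $\mathcal F(Q)=N_{\hat G}(Q,f)/C_{\hat G}(Q)$ [11, 7.4]. Let $\hat{\tilde{\mathcal F}}(Q)$ be its quotient by the inner automorphisms of $Q$, and let $o_{(Q,f)}$ be the sum of the blocks of defect zero of this quotient. The construction comes with two natural bijections.

1.5.1. *For $C_{\hat G}(Q)\le \hat N\le N_{\hat G}(Q,f)$, the simple $k_*\hat Nf$-modules correspond to the simple modules of the part of $\hat{\mathcal F}(Q)$ above $\hat N/C_{\hat G}(Q)$.*

1.5.2. *The simple $k_*N_{\hat G}(Q,f)f$-modules which are projective over $N_{\hat G}(Q,f)/Q$ correspond to the simple $k_*\hat{\tilde{\mathcal F}}(Q)o_{(Q,f)}$-modules.*

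**1.6.** Robinson's condition, in the form of [13, 1.10], reads as follows.

(E) *Every cyclic subgroup $C$ of ${\rm Out}_{k^*}(\hat G)_b$ satisfies*
$${\rm rank}_{\mathcal O}\,\mathcal G_k(\hat G,b)^C=\sum_{(Q,f)}{\rm rank}_{\mathcal O}\,\mathcal G_k\big(\hat{\tilde{\mathcal F}}(Q),o_{(Q,f)}\big)^{C_{(Q,f)}}.\tag{1.6.1}$$
*The sum has one term for each $C$-orbit of conjugacy classes of selfcentralizing Brauer pairs of $b$, and $C_{(Q,f)}$ is the stabilizer of the class of $(Q,f)$.*

**1.7.** For a chain $\mathfrak q=(Q_0<\dots<Q_n)$ of selfcentralizing subgroups in $\mathcal F$, let $\mathcal F(\mathfrak q)$ be its stabilizer in $\mathcal F(Q_n)$, and $\hat{\mathcal F}(\mathfrak q)$ the part of $\hat{\mathcal F}(Q_n)$ above it. These $k^*$-groups form a functor $\widehat{\mathfrak{aut}}$ with respect to subchains and to isomorphisms of chains, the latter acting through conjugation in $\hat G$ [11, Theorem 11.32]. Puig defines $\mathcal G_k(\mathcal F,\widehat{\mathfrak{aut}})$ as the inverse limit of the modules $\mathcal G_k(\hat{\mathcal F}(\mathfrak q))$ under restriction. Set
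$$\mathcal C^n=\bigoplus_{\mathfrak q}\mathcal K\otimes_{\mathcal O}\mathcal G_k\big(\hat{\mathcal F}(\mathfrak q)\big),\tag{1.7.1}$$
with one summand for each isomorphism class of chains of length $n$. The alternating sums of restrictions make $\mathcal C^\bullet$ a finite complex of $\mathcal K{\rm Out}_{k^*}(\hat G)_b$-modules, for the action of [11, 16.3 and 16.4]. Denote its cohomology by $\mathbb H^n$. A compatible family is determined by its terms of length $0$, subject to the conditions given by the chains of length $1$. Hence
$$\mathbb H^0=\mathcal K\otimes_{\mathcal O}\mathcal G_k(\mathcal F,\widehat{\mathfrak{aut}}).\tag{1.7.2}$$
Here is the first main result.

**Theorem 1.8.** *Every block $b$ of every finite $k^*$-group $\hat G$ satisfies* (E). *Moreover, in the Grothendieck group of $\mathcal K{\rm Out}_{k^*}(\hat G)_b$-modules,*
$$[\mathcal K\otimes_{\mathcal O}\mathcal G_k(\hat G,b)]=\sum_{n\ge0}(-1)^n[\mathbb H^n].\tag{1.8.1}$$
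*In particular, if $\mathbb H^n=0$ for all $n\ge1$, there is an isomorphism of such modules*
$$\mathcal K\otimes_{\mathcal O}\mathcal G_k(\hat G,b)\cong\mathcal K\otimes_{\mathcal O}\mathcal G_k(\mathcal F,\widehat{\mathfrak{aut}}).\tag{1.8.2}$$

**1.9.** The last clause of [13, Theorem 1.11] asserts 1.8.2 for all blocks, the higher cohomology being discarded by an appeal to [11, Theorem 14.30]. We do not prove that clause as stated, because it is false: Section 2 gives a counterexample. Equality 1.8.1 is its corrected form.

Theorem 1.8 will follow from the second main result. Recall that an element is *$p$-singular* when $p$ divides its order.

**Theorem 1.10.** *Let $H$ be a finite group and $m\ge1$. Let $q$ be a power of $p$ with*
$$q\ge p^m(m+2)\,(|H|+1)!\,,$$
*and let $\mathfrak M$ be a multiset of $q$ conjugacy classes of $H$ whose images in $H/O_p(H)$ are $p$-singular. Then $p^m$ divides the number of tuples $(x,y,u_1,\dots,u_q)$ generating $H$ such that the classes of the $u_i$ form $\mathfrak M$ and*
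$$[x,y]\,u_1\cdots u_q=1.\tag{1.10.1}$$

**1.11.** For $O_p(H)=1$ and $q$ sufficiently large, this is the divisibility theorem of [10]. The following ideas also belong to that preprint: passing from a block to tuples through the powers of a central element supported on $p$-singular elements, the curve of 3.3, and excluding short Galois orbits by connectedness of a special fibre. Alternating sums over chains and their cancellation come from Knörr and Robinson [6]. Counting in a semidirect product to detect fixed points is a familiar device.

The new step in the proof is Lemma 3.2. Its tools are classical for differential equations: the lattice is of the kind used by Katz [5], and separating solutions by growth goes back to Dwork and Robba [2].

## 2. The obstruction

**2.1.** Take $p=5$, $G=SL_3(5)$, $\hat G=G\times k^*$, and the principal block $b$. Let $B=P\rtimes T$ be the upper triangular subgroup. The selfcentralizing subgroups are $P$ and its six subgroups of order $25$. All the extensions $\hat{\mathcal F}(\mathfrak q)$ split, since the blocks involved are principal.

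Two of the six subgroups are the unipotent radicals $U_1,U_2$ of the maximal parabolic subgroups. Any other one, say $Q$, contains a regular unipotent element, so $B$ is the only Borel subgroup containing it. Hence every $\mathcal F$-morphism $Q\to P$ extends to $P$. The class of $Q$ therefore gives a single class of chains $Q<P$, and $\mathcal F(Q<P)\to\mathcal F(Q)$ is surjective with a $5$-group as kernel. So the component at $Q$ of an element of $\mathbb H^0$ is determined by the component at $P$ and imposes no condition on it.

**2.2.** We have $\mathcal F(U_i)\cong GL_2(5)$ and $\mathcal F(U_i<P)=\mathcal F(P)=B/Z(P)$. Brauer characters identify $\mathcal K\otimes\mathcal G_k(\mathcal F(P))$ with the space $\mathcal R$ of functions on $T$.

The group $GL_2(5)$ has twenty $5$-regular classes. Ten of them meet $T$, in the orbits of the simple reflection $s_i$. Thus the restriction from $U_i$ to the chain $U_i<P$ has a kernel of dimension $10$ and image $\nu_i\mathcal R^{s_i}$. Here $\nu_i$ is a linear character of $T$, which allows for any choice of the lifted homomorphisms. Consequently
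$$\dim\mathbb H^0=20+\dim\big(\nu_1\mathcal R^{s_1}\cap\nu_2\mathcal R^{s_2}\big).\tag{2.2.1}$$

Every linear character of $T$ is the product of an $s_1$-invariant one and an $s_2$-invariant one. So the intersection is isomorphic to $\mathcal R^{\langle s_1,s_2\rangle}$. Its dimension is the number of multisets of three elements of $\mathbb Z/4$ with sum zero. There are five of these: $000$, $013$, $022$, $112$ and $233$.

On the other hand, $G$ has $25$ simple modules, and the Steinberg module does not belong to $b$. We have proved the following.

**Proposition 2.3.** *For the principal $5$-block of $SL_3(5)$, the right-hand side of 1.8.2 has dimension $25$ and the left-hand side has dimension at most $24$.*

## 3. Proof of the second main result

**3.1.** In this section a hat denotes completion. In characteristic zero, a derivation of a field extends uniquely to every algebraic extension, and we keep its name.

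Let $R\subset R'$ be a finite extension of complete discrete valuation rings of characteristic zero, $\tau$ a uniformizer of $R$, and $\delta$ a derivation of $R$.

3.1.1. *We have $\delta(R')\subset R'$ if the extension is unramified, and also if it is tamely ramified and $\delta(\tau)\in\tau R$.*

In the first case $R'=R[y]$, where the minimal polynomial $g$ of $y$ has $g'(y)$ invertible, and it suffices to differentiate $g(y)=0$. In the second case $R'=R_1[z]$, where $R_1/R$ is unramified, $z^e=u\tau$, and both $e$ and $u$ are units of $R_1$. Then
$$e\,\delta(z)/z=\delta(u)/u+\delta(\tau)/\tau.\tag{3.1.2}$$

We use three further standard facts.

3.1.3. *A finite Galois extension of complete discretely valued fields of residue characteristic $p$ has degree a power of $p$ over its maximal tamely ramified subextension* [9, II, §9].

3.1.4. *The completion of an excellent normal ring along an ideal is normal, hence a finite product of domains* [3, IV, 7.8.3].

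3.1.5. *A connected scheme which is proper over a complete discrete valuation ring has a connected special fibre* [3, III, §4.3].

**Lemma 3.2.** *Let $R$ be a complete discrete valuation ring of characteristic zero, with uniformizer $\pi$ and residue characteristic $p$. Let $X$ be a smooth projective curve over $R$ with geometrically connected fibres and function field $F$. Let $t_1,\dots,t_q$ be disjoint sections, $x_i$ the closed point of $t_i$, and $\tau_i$ an equation of $t_i$ at $x_i$.*

*Let $M$ be the function field of a geometrically connected Galois cover of the generic fibre, with group $J$ of order $r$. Suppose that the cover is unramified outside the $t_i$ and that $p$ divides its ramification index at $t_1$. Suppose also that, for some $1\le d\le q$, a derivation $\xi$ of the sheaf of rings $\mathcal O_X$ satisfies*
$$\xi(\pi)=0,\qquad \xi(\tau_1)\in\mathcal O_{X,x_1}^*,\qquad \xi(\tau_i)\in\tau_i\mathcal O_{X,x_i}\quad\text{for } i>d.\tag{3.2.1}$$

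*Extend the scalars to $R[\pi^{1/r!}]$. Let $Y$ be the normalization of $X$ in $M$, and $W$ the set of irreducible components of its special fibre. Then there are nontrivial $p$-subgroups $\Pi_w$ of $J$, for $w\in W$, with the following properties.*

(i) *We have $\Pi_{hw}=h\Pi_wh^{-1}$ for all $h\in J$.*

(ii) *Let $\Sigma$ be the set of closed points of $X$ above which two components $w,w'$ with $\Pi_w\ne\Pi_{w'}$ meet. Then $\Sigma$ has degree at most $d(r+1)$ over the residue field.*

**Proof:** The derivation extends to the new scalars by killing $\pi^{1/r!}$. From now on $\pi$ denotes this new uniformizer. Let $O$ be the local ring of $X$ at the generic point of its special fibre, and $v$ its normalized valuation.

*Step 1: a stable lattice.* Choose a basis of $M/F$ before the extension of scalars. For each member $y$ of this basis take the shortest relation
$$\xi^ny=\sum_{i<n}a_i\,\xi^iy,\qquad a_i\in F,\quad n\le r.$$
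The finite values $v(a_i)$ are multiples of $r!$. Hence the least real number $s\ge0$ satisfying all the inequalities $v(a_i)+s(n-i)\ge0$ is an integer. Put $D=\pi^s\xi$, so that
$$D^ny=\sum_{i<n}\pi^{s(n-i)}a_i\,D^iy.\tag{3.2.2}$$
The module $\Lambda_y=\bigoplus_{i<n}O\,D^iy$ is $D$-stable. So is $\Lambda=\sum_y\Lambda_y$, which is an $O$-lattice in $M$.

If $s>0$, then for some $y$ one of the coefficients in 3.2.2 is a unit. In that case $D$ acts linearly on $\Lambda_y/\pi\Lambda_y$ by a companion matrix which is not nilpotent. Therefore $D^iy$ does not tend to $0$ in the $\pi$-adic topology.

*Step 2: local lattices.* Let $x$ be a closed point of $X$. Put $A=\mathcal O_{X,x}$, let $B$ be the integral closure of $A$ in $M$, and set
$$\Lambda_x=\Lambda\cap B[1/\pi].$$
Normality gives $B=OB\cap B[1/\pi]$. Since $OB$ is also an $O$-lattice, we get $\pi^aB\subset\Lambda_x\subset\pi^{-a}B$ for some $a$. Moreover $O\Lambda_x=\Lambda$ and $\Lambda_x\cap\pi\Lambda=\pi\Lambda_x$. Thus $\bar\Lambda_x=\Lambda_x/\pi\Lambda_x$ is a lattice in $\bar\Lambda=\Lambda/\pi\Lambda$ over the discrete valuation ring $A/\pi A$.

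Apply 3.1.1 to the completions at the maximal ideals of the Dedekind ring $B[1/\pi]$, whose residue fields have characteristic zero. It shows that $\xi$ preserves $B[1/\pi]$ if $x\notin\{x_1,\dots,x_d\}$, and that $\tau_i\xi$ preserves it if $x=x_i$. Accordingly, $\Lambda_x$ is stable under $D$ in the first case and under $\tau_iD$ in the second.

*Step 3: we have $s>0$.* Suppose that $s=0$. Take $x=x_1$ and $\delta=\xi(\tau_1)^{-1}\tau_1\xi$. Then $\delta$ preserves $\Lambda_x$, and we have $\delta(A)\subset\tau_1A$ and $\delta(\tau_1)=\tau_1$. So $\delta$ acts linearly on $\Lambda_x/\tau_1\Lambda_x$, a finite module over the base ring $A/\tau_1A$. Inverting $\pi$, we see that the eigenvalues of $\delta$ on $B[1/\pi]/(\tau_1)$ are integral over the base ring.

Let $e$ be the ramification index at $t_1$, and choose $z$ as in 3.1.2 at a point above $t_1$. Since $\xi$ preserves $R_1$, we have $\delta(u)\in\tau_1R_1$, and so $\delta(z)\equiv z/e\pmod{\tau_1}$. As $z\not\equiv0\pmod{\tau_1}$, the number $1/e$ is an eigenvalue. This is impossible, since $p$ divides $e$.

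*Step 4: the groups $\Pi_w$.* The set $W$ indexes the extensions of $v$ to $M$, and
$$\hat M=M\otimes_F\hat F=\prod_{w\in W}\hat M_w.$$
The derivation $D$ extends continuously to $\hat M$, preserves $\hat\Lambda$, and commutes with $J$. Set
$$S=\{y\in\hat M\mid D^iy\to0\}.\tag{3.2.3}$$
By the Leibniz formula, $S$ is a subring. It contains the idempotents, and it contains $\hat F$ because $s>0$. Hence $S=\prod_wS_w$, where $S_w$ is a field between $\hat F$ and $\hat M_w$. Define
$$\Pi_w={\rm Gal}(\hat M_w/S_w)\le J.$$

Since $S$ is $J$-stable, (i) holds. We have $S\ne\hat M$ by Step 1, and $J$ is transitive on $W$, so every $\Pi_w$ is nontrivial. By 3.1.1, $\xi$ preserves the ring of integers of the maximal tamely ramified subextension of $\hat M_w/\hat F$. That subextension is therefore contained in $S_w$, and $\Pi_w$ is a $p$-group by 3.1.3.

*Step 5: the exceptional points.* Let $\theta$ be the linear endomorphism of $\bar\Lambda$ induced by $D$. Let $\alpha T^j$ be the lowest nonzero term of its characteristic polynomial, so that $j=\dim{\rm Ker}\,\theta^r$. By Step 2, the function $\alpha$ on the special fibre has poles only at $x_1,\dots,x_d$, each of order at most $r$. These points and the zeros of $\alpha$ form a set of degree at most $d(r+1)$. Fix a closed point $x$ outside this set. It remains to prove that $x\notin\Sigma$.

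Let $\hat B\subset\hat M$ be the $\pi$-adic completion of $B$. We claim that

3.2.4. *$S$ is spanned over $\hat F$ by $S\cap\hat B[1/\pi]$.*

The image of $S\cap\hat\Lambda$ in $\bar\Lambda$ has dimension $\dim S$ and lies in ${\rm Ker}\,\theta^r$. So $\dim S\le j$.

Conversely, $\alpha$ is a unit at $x$, so the Cayley–Hamilton theorem gives $\theta^r\bar\Lambda_x=\theta^{r+1}\bar\Lambda_x$. Start with any $y_1\in\Lambda_x$ whose image lies in ${\rm Ker}\,\theta^r$. Given $y_i$ with $D^{ir}y_i=\pi^iz$ and $z\in\Lambda_x$, choose $z'\in\Lambda_x$ such that
$$D^rz\equiv D^{(i+1)r}z'\pmod{\pi\Lambda_x},$$
and put $y_{i+1}=y_i-\pi^iz'$. Then $D^{(i+1)r}y_{i+1}\in\pi^{i+1}\Lambda_x$. The limit of the $y_i$ lies in $S\cap\hat B[1/\pi]$ and has the same image in $\bar\Lambda$ as $y_1$. Lifting a basis of ${\rm Ker}\,\theta^r$ in this way gives $j$ independent elements of $S$, which proves 3.2.4.

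*Step 6: conclusion.* Suppose that $w$ and $w'$ meet at a point above $x$. The ring $B$ is excellent, being essentially of finite type over a complete local ring. By 3.1.4, $\hat B$ is a product of domains. Let $\varepsilon\hat B$ be the factor containing the meeting point. The idempotent $\varepsilon$ has component $1$ at both $w$ and $w'$.

The projection $\varepsilon\hat B\to\hat M_w$ is obtained by localizing a noetherian domain at the prime of $w$ and then completing. It is therefore injective, by Krull's intersection theorem.

Let $h\in\Pi_w$. It fixes $w$, hence also $\varepsilon$. For $y\in S\cap\hat B[1/\pi]$, the element $h(\varepsilon y)-\varepsilon y$ of $\varepsilon\hat B[1/\pi]$ has component $0$ at $w$, so it vanishes. By 3.2.4, $h$ fixes $\varepsilon S$ pointwise, and in particular its factor $S_{w'}$. Thus $\Pi_w\le\Pi_{w'}$, and equality follows by symmetry. ∎

**3.3.** Let $H$, $m$, $q$ and $\mathfrak M$ be as in Theorem 1.10. Lift an ordinary elliptic curve $\bar E$ over $\bar{\mathbb F}_p$ to an elliptic curve $E$ over a discrete valuation ring $R_0$ which is finite over the Witt vectors of $\bar{\mathbb F}_p$. The group scheme $E[q]$ is finite and flat. So, after enlarging $R_0$, there is a point $a\in E(R_0)$ of order $q$ whose reduction $\bar a$ also has order $q$. We may assume that $R_0$ contains the $|H|$-th roots of unity.

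Let $R'$ be the completed local ring of $E^q$ at the generic point of its special fibre. Write $K'$ for its field of fractions and $\kappa'$ for its residue field. The projections give points $s_i\in E(R')$ for $i\in\mathbb Z/q$. The cyclic shift gives an automorphism $\gamma$ of $R'$ with $\gamma(s_i)=s_{i+1}$.

The group $\langle\gamma\rangle$ acts faithfully on $\kappa'$. Hence $R'$ is an unramified Galois extension of the ring $R$ of invariants, whose field of fractions and residue field we call $K$ and $\kappa$.

Let $\gamma$ act semilinearly on $E_{R'}$ by $t\mapsto\gamma(t)+a$. This action permutes the disjoint sections
$$t_i=s_i+ia.\tag{3.3.1}$$
Their sum is an invariant ample divisor, so $E_{R'}$ descends to a smooth projective curve $X$ over $R$. The complement of the $t_i$ descends to an open subset $U$ of $X_K$.

**Lemma 3.4.** *The degree of every divisor on $X_\kappa$ is divisible by $q$.*

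**Proof:** A divisor of degree $n$ gives an invariant divisor on $\bar E_{\kappa'}$. Its sum $g\in\bar E(\kappa')$ for the group law satisfies $\gamma(g)+n\bar a=g$. Now $g$ is a rational map from the smooth variety $\bar E^q$ to the abelian variety $\bar E$, hence a morphism. Evaluating at the origin, which the shift fixes, gives $n\bar a=0$. ∎

**3.5.** By the Riemann existence theorem [4, XIII, 2.12], $\pi_1(U_{\bar K})$ is the profinite group with generators $x,y,u_1,\dots,u_q$ and relation 1.10.1, where $u_i$ is a distinguished generator of inertia at $t_i$. Our tuples are thus the epimorphisms $\varphi\colon\pi_1(U_{\bar K})\to H$ whose multiset of local classes is $\mathfrak M$.

Up to conjugacy, an element of ${\rm Gal}(\bar K/K)$ permutes the $u_i$ and raises them to the power given by the cyclotomic character. That power is $1$ modulo $|H|$. So the Galois group permutes the $H$-conjugacy classes of our epimorphisms. Each class has $|H:Z(H)|$ elements, so it suffices to show that every Galois orbit of classes has length divisible by $p^m$.

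Suppose not. Then the class of some $\varphi$ is fixed by ${\rm Gal}(\bar K/L)$, where $L/K$ is finite and
$$p^m\nmid[L:K].\tag{3.5.1}$$
Put $H_1=H/O_p(H)$, $J=H_1/Z(H_1)$ and $r=|J|$. Since $Z(H_1)$ is a $p'$-group, we have $O_p(J)=1$, and the images of the $u_i$ in $J$ are $p$-singular.

Conjugation by an element of $\pi_1(U_L)$ induces, through $\varphi$, an inner automorphism of $H$ and hence of $H_1$. This defines a continuous homomorphism $\pi_1(U_L)\to J$ extending the surjection $\pi_1(U_{\bar K})\to J$. We obtain a geometrically connected $J$-cover of $X_L$, unramified over $U$, whose ramification index at every $t_i$ is divisible by $p$.

**3.6.** Put $L'=LK'$, and let $R_{L'}$ be its ring of integers. The extension $L'/L$ is unramified and Galois; call its group $\Gamma$. Let $\lambda\subset\lambda'$ be the residue fields, and let $\pi$ be a uniformizer of $L$, hence also of $L'$.

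The degree $[\lambda':\kappa']$ divides $[L':K']$, which divides $[L:K]$. By 3.5.1, $\lambda'$ is generated over $\kappa'$ by $m$ elements: one for the separable part and at most $m-1$ for the rest. By Nakayama's lemma, their lifts together with $\pi$ generate the $R'$-algebra $R_{L'}$.

Let $\partial_i$ be the $R_0$-derivation of $R'$ given by a generating invariant vector field on the $i$-th factor of $E^q$, and extend it to $L'$. Put $d=m+2$. By linear algebra, some combination
$$\xi=c_1\partial_1+\dots+c_d\partial_d,\tag{3.6.1}$$
with $c_i\in L'$ not all zero, kills the $m+1$ generators. After scaling and renumbering, all the $c_i$ are integral and $c_1$ is a unit. Then $\xi(R_{L'})\subset R_{L'}$ and $\xi(\pi)=0$.

Let $\xi$ act on $X_{R_{L'}}=E\times_{R_0}{\rm Spec}\,R_{L'}$ through the second factor. For $\tau_i$ take the pull-back of a local equation of the zero section under $z\mapsto z-s_i-ia$. Then $\partial_j\tau_i=0$ for $j\ne i$, and $\partial_i\tau_i$ is a unit at the closed point of $t_i$. Thus 3.2.1 holds.

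**3.7.** Apply Lemma 3.2 over $R_{L'}$. The special fibre of $Y$ is connected by 3.1.5. If $\Sigma$ were empty, all the $\Pi_w$ would coincide, giving a nontrivial normal $p$-subgroup of $J$. Hence $\Sigma\ne\emptyset$.

Both the cover and $\pi$ are defined over $L$. So $\Gamma$ acts on $Y$, fixing the adjoined root of $\pi$. The kernel of its action on $W$ stabilizes $\Sigma$, and it has index at most $r!$ because $|W|\le r$. The union of the $\Gamma$-translates of $\Sigma$ therefore descends to a divisor on $X_\lambda$ of degree $n$, where
$$0<n\le r!\,d\,(r+1)\le(m+2)\,(|H|+1)!\,.$$

Its direct image on $X_\kappa$ has degree $n[\lambda:\kappa]$, and $[\lambda:\kappa]$ divides $[L:K]$. Lemma 3.4 and 3.5.1 now give $q\le np^{m-1}$, contrary to the choice of $q$. This proves Theorem 1.10. ∎

## 4. Proof of the first main result

**4.1.** We first pass to ordinary finite groups. The transfer from $\hat G$ to its central subgroup $k^*$ is the map $x\mapsto x^{|G|}$. Its kernel $G_1$ is finite and stable under all automorphisms, and $\hat G=k^*G_1$ because $k^*$ is divisible. The algebra $k_*\hat G$ is the direct factor of $kG_1$ given by the natural character of the central $p'$-subgroup $G_1\cap k^*$.

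Thus $b$ is a block of $kG_1$, with the same simple modules and Brauer pairs, and the $k^*$-automorphisms of $\hat G$ embed in ${\rm Aut}(G_1)$. From now on we write $G$ for $G_1$. For computations with characters, we enlarge $\mathcal O$ by a finite extension.

**4.2.** Let $L$ be a finite group and $\beta$ a central idempotent of $kL$. A *weight* of $(L,\beta)$ is a pair $(Q,V)$, where $Q$ is a $p$-subgroup and $V$ is a simple $kN_L(Q){\rm Br}_Q(\beta)$-module which is projective over $N_L(Q)/Q$. Write ${\rm Wt}(L,\beta)$ for the set of conjugacy classes of weights. Write ${\rm Irr}(L,\beta)$ and ${\rm IBr}(L,\beta)$ for the sets of irreducible ordinary and Brauer characters in $\beta$.

For $N\le L$, the *truncation* $z_N$ of an element $z$ of the group algebra is obtained by deleting its terms outside $N$. We use the following textbook facts [7], [16].

4.2.1. *If $Q$ is a $p$-subgroup, $N=N_L(Q)$ and $z\in Z(kL)$, then $z_N-{\rm Br}_Q(z)$ is nilpotent. In particular, $z_N$ is nilpotent whenever $z$ is.*

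4.2.2. *A block idempotent of $\mathcal OL$ is supported on $p$-regular elements, and multiplication by it preserves the span of the $p$-singular class sums* (block orthogonality).

4.2.3. *The generalized decomposition maps give an isomorphism, compatible with automorphisms, between the $\mathcal K$-space with basis ${\rm Irr}(L,\beta)$ and the $\mathcal K$-space with basis the conjugacy classes of pairs $(u,\phi)$, where $u$ is a $p$-element and $\phi\in{\rm IBr}(C_L(u),{\rm Br}_{\langle u\rangle}(\beta))$* (Brauer's Second Main Theorem).

4.2.4. *The subgroup $Q$ of a weight contains every normal $p$-subgroup of $L$.*

4.2.5. *A Brauer pair $(Q,f)$ contains exactly one Brauer pair on each subgroup of $Q$. A pair containing a selfcentralizing pair is selfcentralizing.*

We write $[\Omega]$ for the permutation character of a finite set $\Omega$ with a group action.

**Theorem 4.3.** *If a finite cyclic group $C$ acts on a finite group $G$ and fixes a central idempotent $b$ of $kG$, then $[{\rm IBr}(G,b)]=[{\rm Wt}(G,b)]$ as characters of $C$.*

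**4.4.** The proof occupies 4.4 to 4.8. The fixed points of an automorphism lie in the blocks that it fixes, so we may assume that $b$ is a block. A block of defect zero has one simple module and one weight, so we may also assume that $b$ has positive defect.

For a chain $\mathfrak c=(1=Q_0<\dots<Q_n)$ of $p$-subgroups of $G$, put $|\mathfrak c|=n$. Let $G_{\mathfrak c}$ be its stabilizer, and put $b_{\mathfrak c}={\rm Br}_{Q_n}(b)$, a central idempotent of $kG_{\mathfrak c}$. For $\Phi={\rm Irr}$, ${\rm IBr}$ or ${\rm Wt}$, define a virtual character of $C$ by
$$S(\Phi)=\sum_n(-1)^n\Big[\big\{(\mathfrak c,\phi)\;\big|\;|\mathfrak c|=n,\ \phi\in\Phi(G_{\mathfrak c},b_{\mathfrak c})\big\}/G\Big].\tag{4.4.1}$$
We shall show that all three vanish. Put $G^+=G\rtimes C$.

**Lemma 4.5.** *There is a $G^+$-invariant element $a=\sum a(u)u$ of $\mathcal OG$, supported on $p$-singular elements, whose image in $kG$ differs from $b$ by a nilpotent element.*

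**Proof:** The idempotent $b$ is primitive in $(kG)^{G^+}$, so it has a defect group in the $G^+$-algebra $kG$ [16, §18]. This is a $p$-subgroup $R\le G^+$ such that ${\rm Br}_R(b)\ne0$ and $b={\rm Tr}_R^{G^+}(x)$ for some $x\in(kG)^R$. By 4.2.2 we may take $x$ supported on $p$-regular elements.

If $R\cap G=1$, Mackey's formula gives $b\in{\rm Tr}_1^G(kG)$, so $b$ would have defect zero. We may therefore choose $1\ne z\in Z(R)\cap G$. Put
$$x_0={\rm Br}_R(x)\in kC_G(R),\qquad a_0={\rm Tr}_R^{G^+}(zx_0).$$
Then $a_0$ is supported on $p$-singular elements. With $N=N_{G^+}(R)$, we have
$${\rm Br}_R(a_0)={\rm Tr}_R^N(zx_0),\qquad{\rm Br}_R(b)={\rm Tr}_R^N(x_0).$$
These elements agree modulo the nilpotent ideal of $kC_G(R)$ generated by the $z'-1$ with $z'\in Z(R)\cap G$. Hence $ba_0-b$ is not invertible in the local algebra $Z(kGb)$, so it is nilpotent.

Lift $a_0$ to an invariant element of $\mathcal OG$ with the same support, and multiply it by the block idempotent lifting $b$. By 4.2.2 the result has the required properties. ∎

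**4.6.** We prove that $S({\rm Irr})=0$. Let $N=G^+_{\mathfrak c}$ be the stabilizer of a chain in $G^+$. It is obtained from $G^+$ by taking successively the normalizers of $Q_n,Q_{n-1},\dots,Q_1$, each of which is a subgroup of the group reached before. By 4.2.1 and Lemma 4.5, the reduction of $a_N$ differs from $b_{\mathfrak c}$ by a nilpotent element.

For $\psi\in{\rm Irr}(N)$, the value $\omega_\psi(a_N)$ of the central character is therefore congruent to $1$ or to $0$, according as $\psi$ belongs to $b_{\mathfrak c}$ or not. Let $q$ tend to infinity through the powers of $p$. In $\mathcal K$ we obtain
$$|{\rm Irr}(N,b_{\mathfrak c})|=\lim_q\sum_\psi\omega_\psi(a_N)^q=\lim_q\frac1{|N|}\sum a(u_1)\cdots a(u_q),\tag{4.6.1}$$
where the last sum runs over the solutions of 1.10.1 in $N$. The second equality is Frobenius' formula. Indeed, $\omega_\psi(\sum_{x,y}[x,y])=|N|^2/\psi(1)^2$, and the coefficient of $1$ in a central element $z$ is $|N|^{-1}\sum_\psi\psi(1)^2\omega_\psi(z)$.

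Sum over the chains, and sort the tuples by the subgroup $H$ that they generate:
$$\sum_{\mathfrak c\ {\rm mod}\ G^+}(-1)^{|\mathfrak c|}\,|{\rm Irr}(G^+_{\mathfrak c},b_{\mathfrak c})|=\frac1{|G^+|}\lim_q\sum_{H\le G^+}\mu(H)\,T_q(H).\tag{4.6.2}$$
Here $\mu(H)$ is the sum of $(-1)^{|\mathfrak c|}$ over the chains fixed by $H$, and $T_q(H)$ is the sum of $a(u_1)\cdots a(u_q)$ over the solutions of 1.10.1 generating $H$.

If $U=O_p(H)\cap G$ is nontrivial, then $\mu(H)=0$ by Lemma A2. Otherwise $H\cap G$ embeds in $H/O_p(H)$, so the elements of $H$ in the support of $a$ remain $p$-singular in this quotient. The product $a(u_1)\cdots a(u_q)$ lies in $\mathcal O$ and depends only on the multiset of the $H$-classes of the $u_i$. Theorem 1.10 then gives $T_q(H)\to0$. Thus both sides of 4.6.2 vanish.

Let $\Omega$ be the set of $G$-classes $\omega$ of pairs $(\mathfrak c,\chi)$ with $\chi\in{\rm Irr}(G_{\mathfrak c},b_{\mathfrak c})$, and put $\epsilon(\omega)=(-1)^{|\mathfrak c|}$. The quotient $G^+_{\mathfrak c}/G_{\mathfrak c}$ is cyclic. By Clifford theory, exactly $|C_\omega|$ irreducible characters of $G^+_{\mathfrak c}$ lie above $\chi$, where $C_\omega$ is the stabilizer of $\omega$. Multiplying 4.6.2 by $|C|$, we get
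$$0=\sum_{\omega\in\Omega}\epsilon(\omega)\,|C_\omega|^2=\sum_{\sigma,\sigma'\in C}\ \sum_{\omega\in\Omega^{\langle\sigma,\sigma'\rangle}}\epsilon(\omega).\tag{4.6.3}$$
The same identity holds for every subgroup of $C$. By induction on the order of $C'\le C$, it gives $\sum_{\omega\in\Omega^{C'}}\epsilon(\omega)=0$. This says that $S({\rm Irr})=0$.

**4.7.** By 4.2.3, $S({\rm Irr})$ is the alternating permutation character on the $G$-classes of triples $(\mathfrak c,u,\phi)$, where $u$ is a $p$-element of $G_{\mathfrak c}$ and
$$\phi\in{\rm IBr}\big(C_{G_{\mathfrak c}}(u),{\rm Br}_{\langle u\rangle Q_n}(b)\big).$$
For $u\ne1$, the involution of Lemma A2 with $U=\langle u\rangle$ changes the sign and preserves both the group and the idempotent. Only the terms with $u=1$ remain, so $S({\rm IBr})=S({\rm Irr})=0$.

Similarly, $S({\rm Wt})$ counts the triples $(\mathfrak c,Q,V)$ where $(Q,V)$ is a weight of $(G_{\mathfrak c},b_{\mathfrak c})$. Those with $Q\ne1$ cancel by Lemma A2 with $U=Q$. There are none with $Q=1$. For $|\mathfrak c|\ge1$ this follows from 4.2.4, since $Q_1$ is normal in $G_{\mathfrak c}$, and for $|\mathfrak c|=0$ it holds because $b$ has positive defect. Hence $S({\rm Wt})=0$.

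**4.8.** We finish the proof of Theorem 4.3 by induction on $|G|$.

Suppose that $O_p(G)=1$. Then $G_{\mathfrak c}\ne G$ whenever $|\mathfrak c|\ge1$. A class of chains contributes to $S(\Phi)(\sigma)$ only if $\sigma$ fixes it. Up to sign, it then contributes the number of fixed points on $\Phi(G_{\mathfrak c},b_{\mathfrak c})$ of an element of $G\sigma$ fixing $\mathfrak c$. For $|\mathfrak c|\ge1$, induction shows that these numbers are the same for ${\rm IBr}$ and ${\rm Wt}$. So
$$[{\rm IBr}(G,b)]-[{\rm Wt}(G,b)]=S({\rm IBr})-S({\rm Wt})=0.$$

Suppose instead that $U=O_p(G)\ne1$, and let $\bar b$ be the image of $b$ in $k[G/U]$. The simple modules of $(G,b)$ are those of $(G/U,\bar b)$. The same holds for the weights. Indeed, their subgroups $Q$ contain $U$ by 4.2.4; by 4.2.1, ${\rm Br}_Q(b)$ acts on simple modules as $b_{N_G(Q)}$ does; and this truncation commutes with passage to $G/U$. Induction applies again. ∎

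**4.9.** We now deduce (E). Let $(Q,V)$ be a weight of the block $b$. The restriction of $V$ to the normal subgroup $QC_G(Q)/Q$ of $N_G(Q)/Q$ is semisimple and projective. Hence $V$ lies above a single $N_G(Q)$-orbit of blocks $f$ of $C_G(Q)$, and the pairs $(Q,f)$ are selfcentralizing Brauer pairs of $b$.

By Clifford theory, $V\mapsto fV$ identifies ${\rm Wt}(G,b)$ with the set of $G$-classes of triples $(Q,f,V')$, where $(Q,f)$ is selfcentralizing and $V'$ is a module as in 1.5.2. Lift a generator of the cyclic group in (E) to an automorphism. The two sides of 1.6.1 are then its numbers of orbits on ${\rm IBr}(G,b)$ and on ${\rm Wt}(G,b)$. They are equal by Theorem 4.3.

**4.10.** It remains to prove 1.8.1, whose right-hand side equals $\sum(-1)^n[\mathcal C^n]$. It suffices to compare characters on each cyclic group of automorphisms.

The isomorphism classes of chains in 1.7 are the $G$-classes of chains
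$$\mathfrak q=\big((Q_0,f_0)<\dots<(Q_n,f_n)\big)$$
of selfcentralizing Brauer pairs of $b$, and $\mathcal F(\mathfrak q)=G_{\mathfrak q}/C_G(Q_n)$. By 1.5.1, the summand of $\mathcal C^n$ at $\mathfrak q$ has the natural basis ${\rm IBr}(G_{\mathfrak q},f_n)$. By Theorem 4.3, replacing this set by ${\rm Wt}(G_{\mathfrak q},f_n)$ does not change the character.

Let $(R,V)$ be a weight of $(G_{\mathfrak q},f_n)$. By 4.2.4 we have $Q_0\le R$. The module $V$ lies above one orbit of blocks $h$ of the normal subgroup $C_G(RQ_n)$, and it is induced from $hV$. The condition ${\rm Br}_R(f_n)V=V$ means that $(Q_n,f_n)\le(RQ_n,h)$. By 4.2.5, $h$ determines all the $f_i$. So we are counting, with sign $(-1)^n$, the $G$-classes of the following data:

- a chain $\mathfrak c=(Q_0<\dots<Q_n)$ of $p$-subgroups, and a $p$-subgroup $R\ge Q_0$ normalizing its terms;
- a Brauer pair $(RQ_n,h)$ of $b$ whose subpair on $Q_0$ is selfcentralizing;
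- a simple $kNh$-module which is projective over $N/R$, where $N$ is the stabilizer of $(\mathfrak c,R,h)$ in $G$.

The data with $R\ne Q_0$ cancel by Lemma A2 with $U=R$, since the involution preserves $Q_0$, $RQ_n$ and $N$. If $R=Q_0$ and $n\ge1$, then $N_{Q_1}(Q_0)/R$ is a nontrivial normal $p$-subgroup of $N/R$, so no such module exists. The data with $R=Q_0$ and $n=0$ form ${\rm Wt}(G,b)$, by 4.9. Therefore
$$\sum_n(-1)^n[\mathcal C^n]=[{\rm Wt}(G,b)]=[{\rm IBr}(G,b)].$$
This proves 1.8.1. The last assertion of Theorem 1.8 follows from 1.7.2 and Maschke's theorem. ∎

## Appendix: Cancellation of chains

**A1.** All the cancellations in Section 4 come from one involution, of the kind used in [6]. Let $G$ be a finite group. Consider the pairs $(U,\mathfrak c)$, where $\mathfrak c=(Q_0<\dots<Q_n)$ is a chain of $p$-subgroups of $G$, and $U$ is a $p$-subgroup which normalizes every $Q_i$ and is not contained in $Q_0$.

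**Lemma A2.** *There is an involution $(U,\mathfrak c)\mapsto(U,\mathfrak c')$ of the set of these pairs which changes the length by one, preserves $Q_0$ and the product of $U$ with the last term, and commutes with ${\rm Aut}(G)$. In particular, an automorphism stabilizing $U$ fixes $\mathfrak c$ if and only if it fixes $\mathfrak c'$.*

**Proof:** Let $i$ be the largest index with $U\not\le Q_i$. Then $Q_i<UQ_i$, and $UQ_i\le Q_{i+1}$ if $i<n$. If $UQ_i$ is a term of $\mathfrak c$, delete it; otherwise insert it after $Q_i$. In both cases $Q_i$ remains the last term not containing $U$, so repeating the operation restores $\mathfrak c$. The other assertions follow directly from the construction. ∎
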